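\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\title{Spectral cluster estimates on three-dimensional manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
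Let $M$ be a compact three-dimensional Riemannian manifold with smooth boundary, with Dirichlet or Neumann conditions. We prove that the unit-band spectral projections map $L^2$ to $L^q$ with norm $O(\lambda^{1-3/q})$ for every $q>22/5$. Smith and Sogge proved this for $q\ge5$, and it fails on the ball for $q<22/5$. For $2\le q\le22/5$ we obtain the sharp exponent up to a factor $\lambda^\epsilon$. No assumption is made on the curvature of the boundary.
\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $n\ge2$ with smooth boundary. Let $\Delta_g$ be the Dirichlet or the Neumann Laplacian, and put $\Pi_\lambda=\1_{[\lambda,\lambda+1]}(\sqrt{-\Delta_g})$. When the boundary is empty, Sogge~\cite{Sogge} proved
\begin{equation}\label{eq:Sogge}
 \|\Pi_\lambda f\|_{L^q(M)}\lesssim\lambda^{\frac{n-1}2-\frac nq}\|f\|_{L^2(M)}
\end{equation}
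for $q\ge2(n+1)/(n-1)$. Grieser~\cite{Grieser} observed that whispering gallery modes shorten this range in the presence of a boundary. They make $q\ge(6n+4)/(3n-4)$ necessary. Smith and Sogge~\cite{SS} proved~\eqref{eq:Sogge} in the full range $q\ge8$ for $n=2$. For $n=3$ they obtained $q\ge5$, and left open the interval between $22/5$ and $5$. To our knowledge this has remained the best range for general boundaries. We close the gap, apart from its endpoint.

\begin{theorem}\label{thm:main}
Let $n=3$ and $\lambda\ge1$. For either boundary condition,
\begin{equation}\label{eq:main}
 \|\Pi_\lambda f\|_{L^q(M)}\le C_q\lambda^{1-3/q}\|f\|_{L^2(M)},\qquad \tfrac{22}5<q\le\infty.
\end{equation}
For every $\epsilon>0$,
\begin{equation}\label{eq:main-low}
 \|\Pi_\lambda f\|_{L^q(M)}\le C_\epsilon\lambda^{\frac76(\frac12-\frac1q)+\epsilon}\|f\|_{L^2(M)},\qquad 2\le q\le\tfrac{22}5.
\end{equation}
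\end{theorem}

Neither exponent can be lowered on the Euclidean ball. We do not remove the $\epsilon$ in~\eqref{eq:main-low}, and we do not treat $n\ge4$.

The number $5$ comes from time subdivision. Use a boundary coordinate as time. A ray at angle $\theta$ to the boundary may reflect $\theta^{-1}$ times. On a time interval of length $\theta$, a wave of angular width $\sigma$ gains a factor $\sigma^{q-4}$ in $\int|u|^q$. Taking $\sigma=\theta$ and adding over the intervals requires $q\ge5$.

Our plan for avoiding this loss has parallels in Z.~Zhang's work~\cite{Zhang} on Schr\"odinger waves restricted to geodesics. There a short-time estimate, based on Tacy's $L^2$ bound~\cite{Tacy} for the propagator on a curve, is extended to longer times by counting the returns to a tube and treating transversal returns separately. Local smoothing then glues the time intervals. Here the bound between two curves supplies the gain $\sigma^{q-4}$, and a count of the meetings of two tubes replaces the sum over reflections. Local smoothing does the gluing where the boundary is concave. No theorem of~\cite{Zhang} is needed in the proof.

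The main new point is the construction of the tubes near a convex boundary. The tangential position $y$ of a reflected ray oscillates with its distance $x$ from the boundary. We localize $y+c\,x\xi$ instead, where $\xi$ is the normal momentum and $c$ is chosen to cancel the oscillation. Since $x\xi$ generates dilations, this is compatible with reflection. It lets us follow waves of width $\sigma=\theta^{5/2}$, and $\theta^{-1}\sigma^{q-4}\le1$ then means $q\ge22/5$. An induction on scales handles the directions in which the second fundamental form vanishes.

Several other ideas are borrowed. Doubling and the decomposition by angle are as in~\cite{SS}. Koch, Smith and Tataru~\cite{KST} used overlaps of tubes to improve on time subdivision for Lipschitz metrics on surfaces. We use the Whitney decomposition of Tao, Vargas and Vega~\cite{TVV} and the broad--narrow alternative of Bourgain and Guth~\cite{BG}. Lemma~\ref{lem:transversal} is a bilinear virial argument in the manner of Planchon--Vega~\cite{PV} and Ifrim--Tataru~\cite{IT}. Lemma~\ref{lem:smoothing} is related to Blair's refined local smoothing~\cite{Blair}. The correction $c\,x\xi$ may be viewed as a first step toward Melrose's normal form~\cite{Melrose}, but we use no boundary parametrix.

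Section~\ref{sec:model} introduces a class of model operators and proves the estimate across one reflection. Sections~\ref{sec:concave} and~\ref{sec:convex} treat concave and convex glancing points. Section~\ref{sec:proof} treats degenerate points and proves Theorem~\ref{thm:main}. Section~\ref{sec:sharp} contains the examples.

\subsection*{Notation}
Put $h=\lambda^{-1}$, $q_0=22/5$ and $\mu(q)=1-3/q$. Fix $q\in(q_0,5)$, and then a small $\varepsilon>0$ depending on $q$. Points of $\R^3$ are $(x,z)$ with $z=(t,y)$, and the dual variables are $\xi$ and $\zeta=(\tau,\eta)$. Unlabelled norms are $L^2$ norms or operator norms on $L^2$. Fix an even $\psi\in C_c^\infty((-2,2);[0,1])$ equal to one on $[-1,1]$.

We write $\Op$ and $\Op^w$ for the left and Weyl semiclassical quantizations in $(z,\zeta)$ alone, with $x$ as a parameter. Hamilton fields are also taken in $(z,\zeta)$. A \emph{cutoff} is an $h$-independent function $\chi\in C_c^\infty(\R^5_{x,z,\zeta})$. Errors of size $O(h^{100})$ are \emph{negligible} and are usually omitted.

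For $\delta\le\varsigma\le1$ with $\delta\varsigma\ge h^{1-4\varepsilon}$, let $S(\delta,\varsigma)$ be the class of symbols with support in a fixed compact set and $|\partial_z^j\partial_\zeta^kb|\lesssim\delta^{-|j|}\varsigma^{-|k|}$. The usual calculus~\cite[Chapter~4]{Zworski} applies. In particular, for a fixed symbol $r$,
\begin{equation}\label{eq:comm}
 [\Op^w(r),\Op(b)]=-ih\Op(H_rb)+h^2\delta^{-2}\Op(b'),
\end{equation}
where $b'\in S(\delta,\varsigma)$ is supported in $\supp b$. If $\{b_j\}$ is bounded in $S(\delta,\varsigma)$ and the supports have bounded overlap, then averaging over random signs gives
\begin{equation}\label{eq:Bessel}
 \sum_j\|\Op(b_j)v\|^2+\sum_j\|\Op(b_j)^*v\|^2\lesssim\|v\|^2.
\end{equation}
If also $\sum|b_j|^2\gtrsim1$ on $\supp b$, a parametrix gives $\|\Op(b)v\|^2\lesssim\sum\|\Op(b_j)v\|^2$.

\section{Model operators and one reflection}\label{sec:model}
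\subsection{Flux estimates}
Fix a small absolute constant $\epsilon_0>0$ and a large integer $n_0=n_0(\varepsilon)$. Each argument below uses only a number of derivatives determined by $\varepsilon$, and ``smooth'' is understood in this sense.

\begin{definition}
A \emph{model symbol} is $r(x,z,\zeta)=\tau+\eta^2+e(x,z,\zeta)$, where $e$ is real and smooth, is supported in the unit ball of $\R^5$, and satisfies $\|e\|_{C^{n_0}}\le\epsilon_0$. We put
\[
 R(x)=\Op^w(r(x,\cdot)),\qquad P=h^2D_x^2+R(|x|),\qquad P_\pm=h^2D_x^2+R(\pm x),
\]
and $r_0=r|_{x=0}$, $R_0=R(0)$, $\kappa=\partial_xr|_{x=0}$. For $h\le T\le1$ let
\[
 N_T(u)^2=T^{-1}\|u\|^2+Th^{-2}\|Pu\|^2.
\]
\end{definition}

Constants will be uniform over model symbols. A point with $x=r_0=0$ is \emph{glancing}. It is convex if $\kappa>0$ and concave if $\kappa<0$. Our goal is the estimate
\begin{equation}\label{eq:goal}
 \|\Op(\chi)u\|_q\lesssim h^{-\mu(q)}N_1(u)
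\end{equation}
for every cutoff $\chi$. Since $\Op(\chi)$ is bounded on $L^q$, this is a local question in $(x,z,\zeta)$. If $\widetilde\chi=1$ near $\supp\chi$, the equation and the calculus give
\begin{equation}\label{eq:local}
 N_1(\Op(\chi)u)+\|\Op(\chi)u\|_{H^2_h}\lesssim\|\Op(\widetilde\chi)u\|+h^{-1}\|\Op(\widetilde\chi)Pu\|,
\end{equation}
where $H^k_h$ is the semiclassical Sobolev space. We also use Sobolev's inequality
\begin{equation}\label{eq:Sobolev}
 \|f\|_q\lesssim h^{-\mu(q)-1/2}\|f\|_{H^1_h}.
\end{equation}

We need a local conservation law. Put $\rho_u(z)=\int|u(x,z)|^2dx$. Let $E(x)$ be self-adjoint operators on $L^2(\R^2)$ with kernels $|k(x;z,z')|\le K(z-z')$, where $K$ is even and $h^{-1}\int|v|K(v)\,dv\le\epsilon$. Then
\begin{equation}\label{eq:current}
 -\frac2h\Im\int\bar u\,Eu\,dx=\Div_zJ_E,\qquad |J_E|\lesssim\epsilon\,\mathfrak m*\rho_u,
\end{equation}
for a probability measure $\mathfrak m$. Indeed, $m(z,z')=-\frac2h\Im\int\bar u(x,z)k(x;z,z')u(x,z')\,dx$ is antisymmetric, so one may take
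\[
 J_E(z)=\frac12\int_{\R^2}\int_0^1v\,m(z-sv,z+(1-s)v)\,ds\,dv.
\]

\begin{lemma}\label{lem:flux}
Let $h\le T\le1$ and $N_T(u)\lesssim1$.
\begin{enumerate}
\item[(a)] $\sup_t\|u(t)\|^2_{L^2_{x,y}}\lesssim h^{-1}\|u\|\|Pu\|\lesssim1$.
\item[(b)] Partition the $t$-axis into intervals $I$ of length $S\ge h$, and let $\chi_I(t)$ be bumps adapted to fixed dilates of them. For $p\ge2$,
\[
 \sum_IN_{\min(S,T)}(\chi_Iu)^p\lesssim1+T/S.
\]
\item[(c)] If $\|h^2D_x^2u\|\lesssim\theta^2T^{1/2}$ with $\theta\lesssim1$, then $\|\Op(\chi)u\|_\infty\lesssim h^{-1}\theta^{1/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel of $E=\Op^w(e(|x|,\cdot))$ is $O(\epsilon_0h^{-2}\langle(z-z')/h\rangle^{-10})$. By~\eqref{eq:current},
\[
 \partial_t\rho_u+2h\,\partial_y\Im\int\bar u\,\partial_yu\,dx+\Div J_E=-\frac2h\Im\int\bar u\,Pu\,dx.
\]
For Schwartz $u$, integrate over $\{t<t_0\}$ and absorb the boundary term from $J_E$, which is at most $C\epsilon_0\sup_t\|u(t)\|^2$. Density gives (a).

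Let $S'=\min(S,T)$ and let $t_I$ be the center of $I$. The kernel bound gives
\[
 N_{S'}(\chi_Iu)^2\lesssim S'^{-1}\|\langle(t-t_I)/S\rangle^{-2}u\|^2+S'h^{-2}\|\chi_IPu\|^2.
\]
Each of these numbers is $O(1)$, by (a) if $S<T$, and their sum is $O(T/S')$. This is (b).

For (c), let $u_\nu$ be the smooth dyadic part of $u$ with $|\xi|\asymp\nu$. Since $R(|x|)$ is Lipschitz, $\|Pu_\nu\|\lesssim hT^{-1/2}+h\nu^{-1}T^{1/2}$, while $\|u_\nu\|\lesssim(\theta/\nu)^2T^{1/2}$. Part (a) and Bernstein's inequality in $x$ and $y$ give
\[
 \|\Op(\chi)u_\nu\|_\infty\lesssim h^{-1}\theta(\nu^{-1/2}+\nu^{-1}).
\]
Sum over $\nu\ge\theta^{2/3}$. For the part with $|\xi|\lesssim\theta^{2/3}$, apply (a) to $u$ itself and use Bernstein's inequality.
\end{proof}

\begin{lemma}[Transversal waves]\label{lem:transversal}
Let $\chi_1,\chi_2$ be cutoffs. Suppose that
\[
 |\partial_\zeta r(|x|,z,\zeta_1)\wedge\partial_\zeta r(|x|,z,\zeta_2)|\ge c>0
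\]
whenever $(x,z,\zeta_i)\in\supp\chi_i$ for $i=1,2$. Then $u_i=\Op(\chi_i)u$ satisfy
\[
 \|u_1u_2\|_{q/2}\lesssim h^{-2\mu(q)}N_1(u)^2.
\]
\end{lemma}
\begin{proof}
Normalize $N_1(u)=1$. We may assume that $\chi_i$ is supported in a ball of radius $\epsilon\ll c$, and that the values $V_i$ of $\partial_\zeta r$ at the centers satisfy $|V_1\wedge V_2|\ge c/2$. On the doubled ball, whose center has frequency $\zeta_i$, write
\[
 r=r(|x|,z,\zeta_i)+V_i\cdot(\zeta-\zeta_i)+e_i,
\]
with $e_i$ supported in $|\zeta-\zeta_i|\lesssim\epsilon$ and $|\partial^k_\zeta e_i|\lesssim\epsilon^{2-|k|}$. By~\eqref{eq:local} and~\eqref{eq:current}, there are currents
\[
 J_i=V_i\rho_{u_i}+O(\epsilon\,\mathfrak m*\rho_{u_i}),\qquad\|\Div J_i\|_{L^1}\lesssim1.
\]
Lemma~\ref{lem:flux}(a) bounds them in $L^\infty_tL^1_y$. Differentiating $\iint_{y>y'}J_1^t(t,y)J_2^t(t,y')\,dy\,dy'$ in $t$ gives $|\int J_1\wedge J_2\,dz|\lesssim1$. The same holds for every translate of $J_1$. Thus the finite number $G=\sup_v\int\rho_{u_1}(z+v)\rho_{u_2}(z)\,dz$ satisfies $cG\lesssim1+\epsilon G$, and $G\lesssim1$.

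Put $u_i^\flat=\psi(hD_x/C)u_i$ with $C$ large. Bernstein's inequality gives $\|u_1^\flat u_2^\flat\|^2\lesssim h^{-1}G$, and Lemma~\ref{lem:flux} gives $\|u_1^\flat u_2^\flat\|_\infty\lesssim h^{-2}$. Hence $\int|u_1^\flat u_2^\flat|^{q/2}\lesssim h^{3-q}$. By ellipticity $\|u_i-u_i^\flat\|_{H^1_h}\lesssim h$, so~\eqref{eq:Sobolev} handles the other products.
\end{proof}

\subsection{The smooth estimate}
For a unit vector $l\in\R^2$, let $L^pL^2_l$ denote the $L^2$ norm on lines parallel to $(0,l)$, followed by the $L^p$ norm in the two other variables. Given a cutoff $\chi$, let $\|f\|_X$ denote either of
\[
 h^{1/4}\|\Op(\chi)f\|_4,\qquad h^{1/6}\|\Op(\chi)f\|_{L^6L^2_l}.
\]
For the second we assume that $|l\wedge\partial_\zeta r(\pm x,z,\zeta)|\gtrsim1$ on $\supp\chi$.

\begin{lemma}\label{lem:smooth}
For $h\le T\le1$ we have $\|f\|_X\lesssim T^{-1/2}\|f\|+T^{1/2}h^{-1}\|P_\pm f\|$.
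\end{lemma}
\begin{proof}
The part of $\Op(\chi)f$ away from the characteristic set has $H^1_h$ norm $O(\|P_\pm f\|+h\|f\|)$, and Sobolev's inequality applies. Near a characteristic point choose linear coordinates $(t,y)$ in which $\partial_\tau r\ne0$ and, for the second norm, $l=\partial_y$. The symbol of $P_\pm$ is an elliptic multiple of $\tau+a(t,x,y,\xi,\eta)$. The frequency Hessian of $a$ is definite, because the characteristic surfaces are strictly convex. Use Duhamel's formula on each time interval of length $T$, starting where the $L^2_{x,y}$ norm is smallest, and square-sum. It remains to estimate the microlocalized propagator $W(t)$ of $hD_t+a^w$ for short times. The $L^4$ bound $h^{-1/4}$ is the semiclassical Strichartz estimate~\cite{KTZ}.

By~\cite[Chapter~10]{Zworski}, $W(t)W(s)^*$ has kernel
\[
 (2\pi h)^{-2}\int e^{i((x-x')\xi+(y-y')\eta-(t-s)\widetilde a)/h}\,b\,d\xi\,d\eta,
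\]
where $b$ and $\widetilde a=a+O(t-s)$ are smooth in $(t,s,x,y,\xi,\eta)$. Fix $x,x'$ and suppose $|t-s|\ge h$. Stationary phase in $\xi$ gives a factor $(h/|t-s|)^{1/2}$ and leaves a phase $(y-y')\eta+(t-s)\Phi(y,\eta)$, with $\Phi$ and the amplitude uniformly smooth. H\"ormander's $L^2$ theorem gives
\[
 \|W(t)W(s)^*\|_{L^1_xL^2_y\to L^\infty_xL^2_y}\lesssim(h|t-s|)^{-1/2}.
\]
If $|t-s|\le h$, apply that theorem for each fixed $\xi$. Away from critical points, first integrate by parts in $\xi$. This is the bound on curves of~\cite{Tacy} and~\cite[Lemma~4.1]{Zhang}, for two parallel curves. Interpolation with the $L^2$ bound gives $(h|t-s|)^{-1/3}$ from $L^{6/5}_xL^2_y$ to $L^6_xL^2_y$. Fractional integration and $TT^*$ finish the proof.
\end{proof}

\subsection{Extension across the boundary}
We have $\|R'(x)\|\lesssim1$ and $\|[R(x),R_0]\|\lesssim h|x|$. Fourier inversion gives, for $\phi\in C_c^\infty(\R)$,
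\begin{equation}\label{eq:spectral-comm}
 \|[R(x),\phi(R_0/\theta^2)]\|\lesssim h|x|\theta^{-2}.
\end{equation}
Let $\theta\lesssim1$ run over the numbers $2^kh^{1/3}$, $k\ge0$, and fix $C_0$ large. Put
\[
 \Psi_\theta=\psi(x/\theta^2)\psi(R_0/C_0\theta^2),\qquad
 Z_{h^{1/3}}=\Psi_{h^{1/3}},\qquad Z_\theta=\Psi_\theta-\Psi_{\theta/2}\quad(\theta>h^{1/3}).
\]

\begin{lemma}[One reflection]\label{lem:bounce}
Let $h\le T\le\min(\theta,1)$ and $F=\|f\|_{L^2(|x|\le2\theta^2)}$. Then
\[
 \|Z_\theta f\|_X+N_T(Z_\theta f)\lesssim T^{-1/2}F+T^{1/2}h^{-1}\|Pf\|,\qquad
 \|h^2D_x^2Z_\theta f\|\lesssim\theta^2F+\|Pf\|.
\]
\end{lemma}
\begin{proof}
Write $Z_\theta f$ as a sum of at most three terms $g=\phi_1(x/\theta^2)f_1$, where $f_1=\phi_2(R_0/\theta^2)f$. On $|x|\le2\theta^2$, the equation and~\eqref{eq:spectral-comm} give $\|h^2D_x^2f_1\|\lesssim\theta^2F+\|Pf\|$. Since $\theta^3\ge h$, interpolation on this interval gives $\|hD_xf_1\|\lesssim\theta F+\theta^{-1}\|Pf\|$. Hence $\|Pg\|\lesssim\|Pf\|+h\theta^{-1}F$. It remains to prove that $N_T(g)\le1$ implies $\|g\|_X\lesssim1$.

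We have $\|(P-P_+)g\|\lesssim\theta^2\|g\|$. So Lemma~\ref{lem:smooth} applies directly if $T\le h/\theta^2$, which includes the case $\theta=h^{1/3}$. Otherwise the terms are of three kinds. If $\phi_1$ vanishes near zero, apply Lemma~\ref{lem:smooth} on each side of $x=0$. If $\supp\phi_2\subset[C_0/4,2C_0]$, then $\langle Pg,g\rangle\ge\theta^2\|g\|^2$, and thus $\|P_+g\|\lesssim\|Pg\|$.

Suppose finally that $\supp\phi_2\subset[-2C_0,-C_0/4]$ and $T\ge h/\theta^2$. Let $\Pi$ be the spectral projection of $R_0/\theta^2$ onto $[-4C_0,-C_0/8]$. On its range $-\Pi R(x)\Pi\asymp\theta^2$ for $|x|\le2\theta^2$. Regard $g$ as a function of $x$ with values in $L^2(\R^2)$, and put
\[
 \mathcal E_g(x)=\|hg'(x)\|^2-\langle R(x)g(x),g(x)\rangle.
\]
The equation gives $\|hD_xg\|\lesssim\theta T^{1/2}$. Integrating $\mathcal E_g'$ over $x>0$, we find
\[
 \mathcal E_g(0)\lesssim\|g\|^2+h^{-1}\|Pg\|\|hD_xg\|\lesssim\theta.
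\]
Solve $h^2k''=\Pi R(x)k$ on $[-2\theta^2,0]$ with the Cauchy data of $g$ at zero. Then $|\mathcal E_k'|\lesssim\theta^{-2}\mathcal E_k$, so $\|hk'(x)\|^2+\theta^2\|k(x)\|^2\lesssim\theta$.

Take $\phi_3\in C_c^\infty((-4C_0,-C_0/8))$ equal to one on $\supp\phi_2$. Define $\widetilde g=g$ for $x\ge0$, and $\widetilde g=\psi(x/\theta T)\phi_3(R_0/\theta^2)k$ for $x<0$. The Cauchy data match at zero, and
\[
 P_+\phi_3(R_0/\theta^2)k=[R(x),\phi_3(R_0/\theta^2)]k.
\]
Therefore $\|\widetilde g\|\lesssim T^{1/2}$ and
\[
 \|P_+\widetilde g\|\lesssim\|Pg\|+\Big(h+\frac hT+\frac{h^2}{\theta^2T^2}\Big)T^{1/2}\lesssim hT^{-1/2}.
\]
Lemma~\ref{lem:smooth} gives $\|\1_{x>0}g\|_X\le\|\widetilde g\|_X\lesssim1$. The side $x<0$ is symmetric.
\end{proof}

\begin{corollary}\label{cor:nonglancing}
Estimate~\eqref{eq:goal} holds if $|x|+|r_0|\ge c>0$ on $\supp\chi$.
\end{corollary}
\begin{proof}
Up to a negligible error, $\Op(\chi)$ is a bounded sum of terms $\Op(\chi)Z_\theta$ with $\theta\asymp1$. Interpolate the $L^4$ bound of Lemma~\ref{lem:bounce} with Lemma~\ref{lem:flux}(c), using~\eqref{eq:local}.
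\end{proof}

\section{Concave glancing points}\label{sec:concave}
\begin{lemma}[Local smoothing]\label{lem:smoothing}
Let $\chi$ be supported sufficiently near a glancing point at which $\kappa\le-c_0<0$. If $u=\Op(\chi)u_0$ and $N_1(u_0)\le1$, then
\[
 \|u\|^2_{L^2(|x|\le\theta^2)}\lesssim\theta,\qquad\theta\ge h^{1/3}.
\]
\end{lemma}
\begin{proof}
Change $\partial_xr$ away from $\supp\chi$. By G\aa rding's inequality we may then assume that $R'(x)\le-c<0$ and $\|R'\|+\|R''\|\lesssim1$ for all $x\ge0$. We still have $N_1(u)\lesssim1$. For $\theta\le1$ put $x=\theta^2s$, $\hbar=h/\theta^3$ and $\Xi=\hbar D_s$, keeping the original $L^2$ norm. Then
\[
 \theta^{-2}P=\Xi^2+W(s),\qquad W(s)=\theta^{-2}R(\theta^2|s|).
\]
Let $f(s)=\arctan s$, $\phi(s)=\langle s\rangle^{-1}$, $L=\Xi\tanh\Xi$ and $S=\operatorname{sech}\Xi$. For the bounded operator $\Gamma=f(s)\tanh\Xi$ we have
\[
 |\langle\hbar^{-1}[\theta^{-2}P,\Gamma]u,u\rangle|\lesssim\theta h^{-1}\|u\|\|Pu\|\lesssim\theta.
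\]

We compute the commutator modulo forms bounded by $C\hbar\|\phi u\|^2+C\theta^2\|u\|^2$. Since $f'=\phi^2$, the calculus shows that $\frac i\hbar[\Xi^2,\Gamma]$ equals $2\phi L\phi$. If $k$ is the convolution kernel of $S^2$, then $\frac i\hbar[W,\Gamma]$ has kernel
\[
 -f(s)\frac{W(s)-W(s')}{s-s'}k(s-s').
\]
Replacing the quotient by $W'(s)$ changes the kernel by $O\big((\theta^2+\1_{ss'\le0})|s-s'||k(s-s')|\big)$, because $|s|+|s'|=|s-s'|$ when $ss'\le0$. This error is admissible by Schur's test. Next, $K=-fW'$ satisfies $K\ge c|f|$ and $\|K'\|\lesssim\phi^2+\theta^2$. So $KS^2$ may be replaced by $SKS$. With $v=\phi u$, we obtain
\[
 \langle Lv,v\rangle+\||f|^{1/2}Sv\|^2\lesssim\theta+\hbar\|v\|^2.
\]

Now $\|(1-S)v\|^2+\|\Xi Sv\|^2\lesssim\langle Lv,v\rangle$. Poincar\'e's inequality on $|s|\le2\hbar^{2/3}$ gives $\hbar^{2/3}\|Sv\|^2\lesssim\|\Xi Sv\|^2+\||f|^{1/2}Sv\|^2$. Thus the last error can be absorbed when $\hbar\le\hbar_0$, a small constant, and
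\[
 \hbar^{2/3}\|\phi u\|^2+\||f|^{1/2}\phi u\|^2\lesssim\theta.
\]
This bounds the mass on $|x|\asymp\theta^2$ by $C\theta$. When $\hbar=\hbar_0$ it bounds the mass on all of $|x|\le\theta^2$. Dyadic summation proves the lemma.
\end{proof}

\begin{proposition}\label{prop:concave}
Estimate~\eqref{eq:goal} holds near any glancing point at which $\kappa\le-c_0$. The neighborhood and the constant are uniform for fixed $c_0>0$.
\end{proposition}
\begin{proof}
We may take $u$ as in Lemma~\ref{lem:smoothing}, with a larger cutoff. Lemmas~\ref{lem:bounce} and~\ref{lem:flux}(c), with $T=\min(\theta,1)$, give
\[
 \|\Op(\chi)Z_\theta u\|_4\lesssim h^{-1/4},\qquad\|\Op(\chi)Z_\theta u\|_\infty\lesssim h^{-1}\theta^{1/3}.
\]
Interpolate and sum in $\theta$.
\end{proof}

\section{Convex glancing points}\label{sec:convex}
\begin{proposition}\label{prop:convex}
Estimate~\eqref{eq:goal} holds near any glancing point at which $\kappa\ge c_0$. The neighborhood and the constant are uniform for fixed $c_0>0$.
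\end{proposition}

\subsection{The averaged velocity}
Let $U\subset\R^4_{z,\zeta}$ be a small neighborhood of the point, and let $I_U$ be its projection to the $t$-axis. On $U$ define
\begin{equation}\label{eq:w}
 V=\frac{\partial_\eta r_0}{\partial_\tau r_0},\qquad
 c=\frac{\partial_\eta\kappa-V\partial_\tau\kappa}{3\kappa},\qquad
 w=V-\frac{2c\,r_0}{\partial_\tau r_0}.
\end{equation}
To first order, $w$ is the tangential velocity of a ray averaged between two reflections. On $r_0=0$ we have $\partial_\zeta w\wedge\partial_\zeta r_0=\partial_\zeta V\wedge\partial_\zeta r_0\ne0$. Hence $(t,y,w,r_0)$ are coordinates on $U$. Shrink $U$ so that each value of $\partial_\zeta w$ on $U$ is transversal to each value of $\partial_\zeta r$, for small $x$.

On $r_0=0$ we have $H_{r_0}=\partial_\tau r_0\,(\partial_t+w\partial_y+F\partial_w)$ for a smooth $F(t,y,w)$, which we extend with compact support. Fix $t_*\in I_U$. For $\alpha\in\R^2$ let $\gamma_\alpha$ solve $\ddot\gamma=F(t,\gamma,\dot\gamma)$ with $(\gamma,\dot\gamma)(t_*)=\alpha$. The relation $(y,w)=(\gamma_\alpha,\dot\gamma_\alpha)(t)$ defines coordinates $(t,\alpha,r_0)$ on $U$. With $r$ evaluated at $|x|$,
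\begin{equation}\label{eq:integrals}
 H_r\alpha=O(|x|+|r_0|),\qquad H_rr_0=O(|x|).
\end{equation}
Since $I_U$ is short, Gronwall's inequality gives the following. If $\gamma_\alpha$ and $\gamma_{\alpha'}$ meet at a time in $I_U$, then
\begin{equation}\label{eq:crossing}
 |\dot\gamma_\alpha-\dot\gamma_{\alpha'}|\asymp|\alpha-\alpha'|\quad\text{on }I_U.
\end{equation}

Put $\theta_0=h^{1/4-\varepsilon}$. Let $\theta_0\le\theta\ll1$ and $\max(\theta^{5/2},\theta_0^2)\le\sigma\lesssim1$. A \emph{$(\theta,\sigma)$-symbol} is a function $b$ supported in a fixed compact subset of $U$, in a set of the form $\{|\alpha-\alpha_0|\lesssim\sigma,\ |r_0|\lesssim\theta^2\}$, with
\[
 |\partial_t^i\partial_\alpha^j\partial_{r_0}^kb|\lesssim\sigma^{-|j|}\theta^{-2k}.
\]
We treat two cases together. In the \emph{shell case} we require $|r_0|\asymp\theta^2$ on $\supp b$ and put $\ell=\theta$. In the \emph{layer case} we require nothing more and put $\ell=h^{1/3}$. The notation $\lessapprox$ allows a fixed power of $\log(1/\theta)$ in the first case and of $\log(1/h)$ in the second.

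For $h\le T\le\min(1,\sigma/\theta^2)$, let $K_\theta(\sigma,T)$ be the best constant in
\[
 \|\Op(b)v\|_{q_0}^{q_0}\le K_\theta(\sigma,T)\,h^{-7/5}N_T(v)^{q_0}.
\]
Here $b$ runs over the $(\theta,\sigma)$-symbols and $v$ is supported in $|x|\lesssim\theta^2$. The implicit constants and the compact subset of $U$ in this definition may grow from one use to the next. This happens only a bounded number of times.

By~\eqref{eq:comm} and~\eqref{eq:integrals},
\begin{equation}\label{eq:b-bounded}
 N_T(\Op(b)v)\lesssim N_T(v).
\end{equation}
Writing $\Op(b)v=\Op(\widetilde b)\Op(b)v$ with $\widetilde b=1$ near $\supp b$, we see that $K_\theta\lesssim K_{\theta'}$ in the layer case, if $\theta\le\theta'$ and both are defined. Lemma~\ref{lem:flux}(b) and pseudolocality give
\begin{equation}\label{eq:subdivide}
 K_\theta(\sigma,1)\lesssim T^{-1}K_\theta(\sigma,T),\qquad\theta^{1/2}\le T\le1,\quad\sigma\ge\theta^2.
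\end{equation}

\subsection{Summation over reflections}
Put $\Lambda(\sigma)=\min\big(\sigma^{2/5},\,\sigma^{6/5}(\ell/h)^{2/5}\big)$. A weighted geometric mean gives
\begin{equation}\label{eq:Lambda}
 \Lambda(\sigma)/\sigma\le(\ell/h)^{3/10}.
\end{equation}

\begin{lemma}\label{lem:terminal}
We have $K_\theta(\sigma,T)\lessapprox(1+T/\ell)\Lambda(\sigma)$.
\end{lemma}
\begin{proof}
Take a partition of unity $\chi_I(t)$ at scale $\ell$, and put $f=\chi_I\Op(b)v$. By~\eqref{eq:b-bounded} and Lemma~\ref{lem:flux}(b), it suffices to prove
\[
 \|f\|_{q_0}^{q_0}\lessapprox h^{-7/5}\Lambda(\sigma)N^{q_0},\qquad N=N_{\min(T,\ell)}(f).
\]
Let $(z(t),\zeta(t))$ be the point with coordinates $(t,\alpha_0,0)$. Let $l$ be the direction of $\partial_\zeta w$ there, at a fixed time in $\supp\chi_I$. On $\supp\chi_Ib$ we have $|z-z(t)|+|w-\dot\gamma_{\alpha_0}(t)|\lesssim\sigma$ and $|\zeta-\zeta(t)|\lesssim\sigma+\theta^2$. Taylor's formula for $w$ gives
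\[
 |l\cdot(\zeta-\zeta(t))|\lesssim\sigma+(\ell+\theta^2)\theta^2\lesssim\sigma.
\]
Thus $f=\Op\big(\psi(l\cdot(\zeta-\zeta(t))/C\sigma)\big)f$. This operator is a modulated convolution along $l$ at scale $h/\sigma$. Consequently
\begin{equation}\label{eq:Bernstein}
 \|f\|_p\lesssim(\sigma/h)^{1/2-1/p}\|f\|_{L^pL^2_l},\qquad p\ge2.
\end{equation}

If $s$ has distance $\gtrsim\theta^2$ from the values of $r_0$ on $\supp b$, then $R_0-s$ has a parametrix there which is holomorphic in $s$. By the Helffer--Sj\"ostrand formula, $f$ is therefore the sum of the $Z_{\theta'}f$ with $\ell\lesssim\theta'\lesssim\theta$. Lemma~\ref{lem:bounce} gives
\[
 \|f\|_4\lessapprox h^{-1/4}N,\qquad\|f\|_{L^6L^2_l}\lessapprox h^{-1/6}N.
\]
By~\eqref{eq:Bernstein}, $\|f\|_6^6\lessapprox h^{-3}\sigma^2N^6$. Since $q_0=\frac45\cdot4+\frac15\cdot6$, H\"older's inequality gives the first bound in $\Lambda$. Interpolating the mixed bound with $\|f\|\le\ell^{1/2}N$ gives $\|f\|_{L^{q_0}L^2_l}^{q_0}\lessapprox h^{-3/5}\ell^{2/5}N^{q_0}$. Then~\eqref{eq:Bernstein} gives the second.
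\end{proof}

\subsection{Transport along tubes}
In this subsection assume that
\begin{equation}\label{eq:scales}
 \theta^{1/2}\le T\le1,\qquad\theta^4T^3\ge\theta_0^4,\qquad\text{and put}\quad\varsigma=\theta^2T,\quad\delta=\theta^2T^2.
\end{equation}
Then $\delta\ge\theta^3$ and $\delta\varsigma\ge h^{1-4\varepsilon}$. Let $v$ be supported in $|x|\lesssim\theta^2$, with $N_T(v)\le1$. Partition $I_U$ into intervals $I$ of length $\asymp T$, with centers $t_I$. For each $I$ and $j\in\Z^2$ put $\gamma_j=\gamma_{\varsigma j}$ and
\[
 b_j=\psi\Big(\frac{t-t_I}{CT}\Big)\psi\Big(\frac{|\alpha-\varsigma j|}{C\varsigma}\Big)\psi\Big(\frac{r_0}{C\theta^2}\Big)\chi_U,\qquad v_j=\Op(b_j)v.
\]
Here $C$ is large, and $\chi_U\in C_c^\infty(U)$ equals one near the compact set under consideration. We suppress the index $I$. The \emph{tube} $(j,k)$, for $k\in\Z$, is the set
\[
 \{z:t\in I_U,\ |y-\gamma_j(t)-k\delta|\le C'\delta\},
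\]
with $C'$ a sufficiently large constant.

\begin{lemma}\label{lem:transport}
There are numbers $m_{j,k}\ge0$ and functions $e_j$ with
\[
 \sum_{I,j}\Big(\sum_km_{j,k}+\delta^{-1}\|e_j\|^2\Big)\lesssim1
\]
and the following property. If $J$ is an interval and $Q\subset J\times\R$ is measurable, then
\begin{equation}\label{eq:transport}
 \|\1_Q(z)v_j\|^2\lesssim|J|\sum_{k:\ (j,k)\text{ meets }Q}m_{j,k}+\|\1_Q(z)e_j\|^2.
\end{equation}
\end{lemma}
\begin{proof}
By~\eqref{eq:integrals}, $H_rb_j\in T^{-1}S(\varsigma,\varsigma)$ for $|x|\lesssim\theta^2$. Hence~\eqref{eq:comm} and~\eqref{eq:Bessel} give $\sum_{I,j}N_T(v_j)^2\lesssim1$.

\emph{The corrected position.} Let $B=\frac12(xhD_x+hD_xx)$, so that $e^{isB/h}f(x)=e^{s/2}f(e^sx)$. Let $c_j$ be the value of the function $c$ in~\eqref{eq:w} at some point of $\supp b_j$. Put
\[
 Y_j=y-\gamma_j(t)+c_jB.
\]
The operators $t$, $y$ and $B$ commute. For $|s|\le h/\delta$, conjugation gives
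\[
 e^{-isY_j/h}Pe^{isY_j/h}=e^{2c_js}h^2D_x^2+\Op^w\big(r(e^{-c_js}|x|,z,\tau-s\dot\gamma_j,\eta+s)\big)+O(h|s|).
\]
By Taylor's formula in $s$, this equals $e^{2c_js}P+s\Op^w(A_j)+O(s^2+h|s|)$ on functions of bounded tangential frequency, where
\[
 A_j=\big(\partial_\eta r-\dot\gamma_j\partial_\tau r-c_j|x|\partial_xr-2c_jr\big)(|x|,z,\zeta).
\]
The function $|x|$ has not been differentiated. Inserting $r=r_0+|x|\kappa+O(x^2)$ and~\eqref{eq:w}, we find
\[
 A_j=\partial_\tau r_0\,(w-\dot\gamma_j)+(c-c_j)(2r_0+3|x|\kappa)+|x|(V-\dot\gamma_j)\partial_\tau\kappa+O(x^2).
\]
On $\supp b_j$ we have $|w-\dot\gamma_j|\lesssim\varsigma$, $|c-c_j|\lesssim T$ and $|V-\dot\gamma_j|+|r_0|\lesssim\theta^2$. Thus $A_j=O(\varsigma)$ there for $|x|\lesssim\theta^2$. Since $A_j$ has bounded derivatives, $\Op^w(A_j)v_j=\varsigma\Op(b_j')v$, where $b_j'\in S(\varsigma,\varsigma)$ is supported in $\supp b_j$. Also $|s|\varsigma+s^2+h|s|\lesssim h/T$. By~\eqref{eq:Bessel},
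\[
 \sum_{I,j}N_T(e^{isY_j/h}v_j)^2\lesssim1,\qquad|s|\le h/\delta.
\]

Choose a Schwartz function $\phi$ with $\supp\widehat\phi\subset[-1,1]$ and $|\phi|\ge1$ on $[-1,1]$. Put
\[
 v_{j,k}=\phi(Y_j/\delta-k)v_j,\qquad m_{j,k}=N_T(v_{j,k})^2.
\]
The $v_{j,k}$ are the Fourier coefficients of $s\mapsto\widehat\phi(s)e^{isY_j/\delta}v_j$. Parseval's identity gives $\sum m_{j,k}\lesssim1$, and Lemma~\ref{lem:flux}(a) gives $\|\1_J(t)v_{j,k}\|^2\lesssim|J|m_{j,k}$.

Let $G=1-\psi(B/C_2\theta^3)$ with $C_2$ large, and put $e_j=Gv_j$. On the spectral set $|B|\le2C_2\theta^3$ we have $Y_j=y-\gamma_j(t)+O(\delta)$. The joint spectral theorem now gives~\eqref{eq:transport}.

\emph{The error.} Write $f=v_j$. Cutting off the symbol gives $R(|x|)f=E(x)f$, with $\|E(x)\|\lesssim\theta^2$ and $\|E'(x)\|\lesssim1$. For $f^\sharp=(1-\psi(hD_x/C_1\theta))f$ it follows that
\[
 \|h^2D_x^2f^\sharp\|\le\|Pf\|+C\theta^2\|f^\sharp\|+Ch\theta^{-1}\|f\|.
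\]
The middle term is absorbed if $C_1$ is large. Put $\widetilde B=\psi(x/C\theta^2)\,xhD_x\,\psi(hD_x/C_1\theta)$, where the first factor equals one near $\supp f$. Then
\[
 \|(B-\widetilde B)f\|\lesssim\theta^2\|hD_xf^\sharp\|+h\|f\|\lesssim\theta\|Pf\|+h\|f\|.
\]
We have $\|\widetilde B\|\lesssim\theta^3$, and differentiating the dilates of $\widetilde B$ gives $\|[B,\widetilde B]\|\lesssim h\theta^3$. Fourier inversion gives $\|[G,\widetilde B]\|\lesssim h$. Hence
\[
 C_2\theta^3\|Gf\|\le\|GBf\|\le C\theta^3\|Gf\|+C\big(\theta\|Pf\|+h\|f\|\big).
\]
For $C_2$ large we obtain $\|e_j\|^2\lesssim h^2\theta^{-6}T\,N_T(v_j)^2$. Finally $h^2\theta^{-6}T\le\delta$, because $h\le\theta^4T^3$.
\end{proof}

\begin{lemma}[Counting meetings]\label{lem:recursion}
Assume~\eqref{eq:scales} and $\sigma_0\ge\varsigma$. For each $\sigma=2^k\varsigma\lesssim\sigma_0$, $k\ge0$, choose any $T_\sigma$ with $\delta/(\sigma+\theta^2)\le T_\sigma\le T$. Then
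\begin{equation}\label{eq:recursion}
 K_\theta(\sigma_0,T)\lessapprox\max_\sigma\Big(1+\frac{\theta^2}\sigma\Big)K_\theta(\sigma,T_\sigma).
\end{equation}
In particular,
\begin{equation}\label{eq:one-step}
 K_\theta(\sigma_0,T)\lessapprox\sigma_0^{2/5}+\frac{\theta^2T^2}{\ell}\max_{\theta^2T\le\sigma\lesssim\sigma_0}\frac{\Lambda(\sigma)}\sigma.
\end{equation}
\end{lemma}
\begin{proof}
Let $b$ be a $(\theta,\sigma_0)$-symbol and $f=\Op(b)v$. Take a partition of unity $\sum_j\chi(\alpha/\varsigma-j)=1$. For a dyadic square $\omega$ of side $\sigma$ in the $\alpha$-plane put
\[
 b_\omega=b\sum_{\varsigma j\in\omega}\chi(\alpha/\varsigma-j),\qquad f_\omega=\Op(b_\omega)v.
\]
The Whitney decomposition gives $f^2=\sum_\sigma\sum_{\omega\sim\omega'}f_\omega f_{\omega'}$. Each square is related to boundedly many others. If $\sigma>\varsigma$, related squares have distance $\asymp C_3\sigma$, where $C_3$ is a large constant. There are $O(\log(1/\theta))$ scales.

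Fix $I$, $\sigma$ and a related pair with $f_\omega f_{\omega'}\not\equiv0$. Put $\delta_\sigma=(\sigma+\theta^2)T_\sigma\ge\delta$, and let $\gamma$ be the curve associated with the center of $\omega$. Cover $I\times\R$ by cells $Q$ forming a grid of mesh $T_\sigma\times\delta_\sigma$ in the variables $(t,y-\gamma(t))$. Let $\chi_Q$ be an adapted bump equal to one on $Q$, and let $Q^*$ be a fixed larger dilate. Put $m_\omega(Q)=N_{T_\sigma}(\chi_Qf_\omega)^2$. There is a $(\theta,\sigma)$-symbol equal to one near $\supp b_\omega$, so
\begin{equation}\label{eq:cell}
 \|\chi_Qf_\omega\|_{q_0}^{q_0}\lesssim K_\theta(\sigma,T_\sigma)h^{-7/5}m_\omega(Q)^{q_0/2}.
\end{equation}

On $\supp b_\omega$, for $|x|\lesssim\theta^2$, we have $H_r(y-\gamma(t))=O(\sigma+\theta^2)$. Together with~\eqref{eq:integrals}, this gives $H_r(\chi_Qb_\omega)\in T_\sigma^{-1}S(\delta,\varsigma)$. The second term in~\eqref{eq:comm} has size $h^2\min(\delta_\sigma,\varsigma)^{-2}\lesssim h/T_\sigma$. Let $\omega^*$ be the set of $j$ with $\varsigma j\in\omega$. The symbols $b_j$, $j\in\omega^*$, cut off to $Q^*$, are jointly elliptic on $\supp\chi_Qb_\omega$. Therefore
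\[
 m_\omega(Q)\lesssim T_\sigma^{-1}\sum_{j\in\omega^*}\|\1_{Q^*}v_j\|^2+T_\sigma h^{-2}\|\chi_Q\Op(b_\omega)Pv\|^2.
\]
Apply Lemma~\ref{lem:transport}, and note that $T_\sigma\gtrsim\delta$. We obtain
\[
 m_\omega(Q)\lesssim s_\omega(Q)+\sum_{j\in\omega^*}\ \sum_{k:\ (j,k)\text{ meets }Q^*}m_{j,k},
\]
where $s_\omega(Q)$ collects the terms containing $e_j$ and $Pv$. Moreover
\[
 \sum_Qs_\omega(Q)+\sum_{j\in\omega^*}\sum_km_{j,k}\le M_{I,\omega},\qquad\sum_{I,\omega}M_{I,\omega}\lesssim1,
\]
for suitable numbers $M_{I,\omega}$. The same estimates hold for $\omega'$, with the same cells.

Let $j\in\omega^*$ and $j'\in\omega'^*$. We claim that two tubes $(j,k)$ and $(j',k')$ both meet at most $C(1+\theta^2/\sigma)$ of the $Q^*$. Each tube meets $O(1)$ cells per time step. If $\sigma=\varsigma$, there are only $O(T/T_\sigma)=O(1+\theta^2/\sigma)$ time steps. If $\sigma>\varsigma$, the $z$-supports of $b_\omega$ and $b_{\omega'}$ intersect. For $C_3$ large,~\eqref{eq:crossing} then gives $|\dot\gamma_j-\dot\gamma_{j'}|\gtrsim\sigma$ on $I_U$. So the tubes are within $O(\delta_\sigma)$ of each other only during one time interval of length $O(\delta_\sigma/\sigma)$. This proves the claim, and hence
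\[
 \sum_Qm_\omega(Q)m_{\omega'}(Q)\lesssim(1+\theta^2/\sigma)M_{I,\omega}M_{I,\omega'}.
\]
Since $m_\omega(Q)\lesssim M_{I,\omega}$ and $q_0\ge4$, H\"older's inequality and~\eqref{eq:cell} yield
\[
 \|f_\omega f_{\omega'}\|_{L^{q_0/2}(t\in I)}\lesssim\Big((1+\theta^2/\sigma)K_\theta(\sigma,T_\sigma)h^{-7/5}\Big)^{2/q_0}(M_{I,\omega}M_{I,\omega'})^{1/2}.
\]
Summing over the pairs, over $I$ and over $\sigma$ proves~\eqref{eq:recursion}.

For~\eqref{eq:one-step}, take $T_\sigma=\delta/(\sigma+\theta^2)$ and use Lemma~\ref{lem:terminal}. Since $\theta^2\le\delta/\ell$, we have $(1+\theta^2/\sigma)(1+T_\sigma/\ell)\lesssim1+\delta/(\sigma\ell)$.
\end{proof}

\subsection{Choice of scales}
\begin{lemma}\label{lem:numerology}
In the shell case $K_\theta(1,1)\lessapprox1$. In the layer case $K_{\theta_0}(1,1)\lesssim h^{-3\varepsilon}$.
\end{lemma}
\begin{proof}
In both cases we first use~\eqref{eq:recursion} with $T=1$. Then $\sigma\ge\theta^2$, so the prefactor is bounded, and any $T_\sigma\in[\theta^2/\sigma,1]$ is allowed.

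\emph{The shell case.} For $\sigma\ge\theta^{5/3}$ take $T_\sigma=\theta^2/\sigma$. Lemma~\ref{lem:terminal} gives the bound $(1+\theta/\sigma)\sigma^{2/5}\lesssim1$. For $\sigma<\theta^{5/3}$ take $T_\sigma=1$. The time
\[
 T=\max\big(\theta^{1/2},(\theta_0/\theta)^{4/3}\big)
\]
satisfies~\eqref{eq:scales}. By~\eqref{eq:subdivide} and~\eqref{eq:one-step},
\[
 K_\theta(\sigma,1)\lessapprox\theta^{2/3}T^{-1}+\theta T\max_{\sigma'\ge\theta^2T}\Lambda(\sigma')/\sigma'.
\]
The first term is at most $\theta^{1/6}$. If $T=\theta^{1/2}$, the second is at most $\theta^{3/2}(\theta^{5/2})^{-3/5}=1$. Otherwise~\eqref{eq:Lambda} bounds it by
\[
 \theta^{-1/3}\theta_0^{4/3}(\theta/h)^{3/10}=h^{-4\varepsilon/3}(h/\theta)^{1/30}\le1,
\]
since $h/\theta\le h^{3/4}$ and $\varepsilon$ is small.

\emph{The layer case.} Take $T_\sigma=\max(\theta_0^2/\sigma,\theta_0^{4/11})$ and put $\theta=\theta_0T_\sigma^{-3/4}$. The pair $(\theta,T_\sigma)$ satisfies~\eqref{eq:scales}, and $\sigma\ge\theta^2T_\sigma$. Hence~\eqref{eq:one-step} gives
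\[
 K_{\theta_0}(\sigma,T_\sigma)\lesssim K_\theta(\sigma,T_\sigma)\lessapprox1+\theta_0^2T_\sigma^{1/2}h^{-1/3}\max_{\sigma'\lesssim\sigma}\Lambda(\sigma')/\sigma'.
\]
If $T_\sigma=\theta_0^2/\sigma$, use $\Lambda(\sigma')/\sigma'\lesssim\sigma^{1/5}h^{-4/15}$. The last term is then bounded by a constant times
\[
 \theta_0^3\sigma^{-3/10}h^{-3/5}\le\theta_0^{12/5}h^{-3/5}=h^{-12\varepsilon/5}.
\]
If $T_\sigma=\theta_0^{4/11}$, then~\eqref{eq:Lambda} bounds it by $\theta_0^{24/11}h^{-8/15}$. This is at most one for small $\varepsilon$, since $6/11>8/15$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:convex}}
Let $N_1(u)\le1$. By~\eqref{eq:local} we may assume that $u$ is supported where $|x|$ is small, so that $\partial_xr\ge c_0/2$ over $U$. Decompose a given $\chi\in C_c^\infty(U)$ as $\sum b_\theta$, over $\theta=2^k\theta_0$. The symbol $b_{\theta_0}$ is supported in $|r_0|\lesssim\theta_0^2$, and the others in $|r_0|\asymp\theta^2$. Corollary~\ref{cor:nonglancing} handles $\theta\asymp1$. Choose a $(\theta,1)$-symbol $\widetilde b_\theta$ equal to one near $\supp b_\theta$.

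Let $f$ be $\Op(b_\theta)u$ or $\Op(\widetilde b_\theta)u$. By~\eqref{eq:comm} and~\eqref{eq:integrals}, $\|Pf\|_{L^2(|x|\le d)}\lesssim hd\theta^{-2}$ for $d\ge\theta^2$. If $|x|\asymp d\ge C\theta^2$, then $r\gtrsim d$ near the support of the symbol. For a bump $\chi_d(x)$ adapted to $|x|\asymp d$, pairing $Pf$ with $\chi_d^2f$ and using G\aa rding's inequality gives
\[
 \|hD_x(\chi_df)\|^2+d\|\chi_df\|^2\lesssim hd\theta^{-2}\|\chi_df\|+h^2\|\chi_d'f\|^2.
\]
Use this twice, with nested bumps. Since $\theta^4\ge h$, we get $\|\chi_df\|\lesssim h\theta^{-2}+h^2d^{-3}\lesssim h\theta^{-2}$. One more use gives $\|hD_x(\chi_df)\|\lesssim d^{1/2}h\theta^{-2}$.

Thus $(1-\psi(x/C\theta^2))\Op(b_\theta)u$ has $H^1_h$ norm $O(h^{1/2+2\varepsilon}\log(1/h))$. These terms are summable by~\eqref{eq:Sobolev}. The same bounds show that
\[
 v=\psi(x/C\theta^2)\Op(\widetilde b_\theta)u
\]
satisfies $N_1(v)\lesssim1$. The remaining part of $\Op(b_\theta)u$ is $\Op(b_\theta)v$. It obeys~\eqref{eq:b-bounded}, and the equation gives $\|h^2D_x^2\Op(b_\theta)v\|\lesssim\theta^2$. Interpolating Lemma~\ref{lem:flux}(c) with the $L^{q_0}$ bound, we obtain
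\[
 \|\Op(b_\theta)v\|_q\lesssim h^{-\mu(q)}K_\theta(1,1)^{1/q}\,\theta^{(1-q_0/q)/3}.
\]
By Lemma~\ref{lem:numerology} the shells are summable, and the term $\theta=\theta_0$ is $O(h^{-\mu(q)})$ if $\varepsilon$ is small in terms of $q-q_0$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Corollary~\ref{cor:nonglancing} and Propositions~\ref{prop:concave} and~\ref{prop:convex} prove~\eqref{eq:goal} whenever
\begin{equation}\label{eq:nondegenerate}
 |x|+|r_0|+|\kappa|\ge c>0\quad\text{on }\supp\chi.
\end{equation}
Fix a cutoff $\chi_*$ equal to one on the unit ball. Let $\cA(h)$ be the supremum of the best constants in~\eqref{eq:goal} for $\chi_*$, over all model symbols and all semiclassical parameters in $[h,1]$. It is finite by~\eqref{eq:local} and~\eqref{eq:Sobolev}. We show that it is bounded.

\subsection{Rescaling}
Let $\gamma(t)=(t,y(t),\tau(t),\eta(t))$ be an integral curve of $H_{r_0}/\partial_\tau r_0$ in $r_0=0$, and put $\kappa_\gamma=\kappa\circ\gamma$. For $0<a\ll1$ and $0<T\le a^{2/5}$ consider the box
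\[
 \cB=\{|t-t_0|\le T,\ |x|\le aT,\ |y-y(t)|\le aT,\ |\eta-\eta(t)|\le a,\ |r_0|\le a^2\}.
\]
Its dilates are defined by multiplying the five bounds by a constant. Let $\beta_\cB$ be the product of the five corresponding functions $\psi$, and let $\widetilde\beta_\cB$ be the same function for a large fixed dilate. In the next lemma $a$ and $T$ are independent of $h$.

\begin{lemma}\label{lem:rescale}
There is $\epsilon_1>0$ with the following property. Suppose that $a$ is small and
\begin{equation}\label{eq:flat}
 T|\kappa_\gamma(t_0)|+T^2|\dot\kappa_\gamma(t_0)|\le\epsilon_1a.
\end{equation}
Let $b$ be a cutoff supported in $2\cB$. Assume that, for each $(x,z)$, it has bounded derivatives in the variables $(\eta/a,r_0/a^2)$. If $N_1(u)\le1$ and $h$ is small, then
\[
 \|\Op(b)u\|_q\le C\cA(h)\,a^{1-4/q}h^{-\mu(q)}\big(m_\cB^{1/2}+O_{a,T}(h)\big),
\]
where $C$ is independent of $a$ and $T$, and
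\[
 m_\cB=T^{-1}\|\Op(\widetilde\beta_\cB)u\|^2+Th^{-2}\|\Op(\widetilde\beta_\cB)Pu\|^2.
\]
The same holds for any fixed smooth real symbol $r$ such that $c_1=\partial_\tau r_0>0$ and $c_2=\frac12(\partial_\eta-\dot y\partial_\tau)^2r_0>0$ at $\gamma(t_0)$.
\end{lemma}
\begin{proof}
Replace $y(t),\tau(t),\eta(t)$ by their Taylor polynomials of degree ten at $t_0$. This moves $\cB$ within a fixed dilate, and it avoids a loss of derivatives below. Put $Y=y-y(t)$ and conjugate by $e^{i\varphi/h}$, where
\[
 \varphi=\eta(t)Y+\int_{t_0}^t(\tau+\eta\dot y).
\]
Up to an $O(h)$ operator, the tangential symbol becomes
\[
 \widetilde r(x,t,Y,\Sigma,H)=r\big(x,t,y(t)+Y,\tau(t)+\dot\eta Y-\dot yH+\Sigma,\eta(t)+H\big).
\]
By Hamilton's equations, its Taylor series at $(0,t_0,0,0,0)$ has no terms $s^j$, $s^jY$ or $s^jH$ with $j\le8$, where $s=t-t_0$. Now rescale by
\[
 s=Tt',\quad(x,Y)=aT(x',y'),\quad(\xi,H)=a(\xi',\eta'),\quad\Sigma=a^2\tau',\quad h'=\frac h{a^2T},
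\]
and divide the operator by $a^2$. The monomial $s^jx^kY^lH^m\Sigma^p$ is multiplied by $T^{j+k+l}a^{k+l+m+2p-2}$. All derivatives of order at least seven gain a factor $a^{4/5}$. Thus, in $C^{n_0}$ on bounded sets,
\[
 a^{-2}\widetilde r=c_1\tau'+c_2\eta'^2+\frac Ta\big(\kappa_\gamma(t_0)+T\dot\kappa_\gamma(t_0)t'\big)x'+O(a^{1/5}).
\]
A further fixed scaling makes $c_1=c_2=1$ and sends $2\cB$ into the ball of radius $1/4$. By~\eqref{eq:flat}, the new symbol agrees with a model symbol on the ball of radius $1/2$.

Cut off the rescaled function to that ball, and apply the definition of $\cA(h)$ together with~\eqref{eq:local}. Note that $h\le h'\le1$ for small $h$. The scaling factor is
\[
 (a^2T^3)^{1/q-1/2}(a^2T)^{\mu(q)}=a^{1-4/q}T^{-1/2},
\]
and the source term carries the additional factor $(h'a^2)^{-1}=T/h$. Finally, the inverse Fourier transform of $b(x,z,\cdot)$ has uniformly bounded $L^1$ norm. By Schur's test, $\Op(b)$ is bounded on $L^q$ independently of $a$ and $T$, once $h$ is small.
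\end{proof}

\subsection{Degenerate glancing points}
\begin{proposition}\label{prop:model}
We have $\sup_{0<h\le1}\cA(h)<\infty$.
\end{proposition}
\begin{proof}
Let $a$ be small, let $h\le h_0(a)$, and let $N_1(u)\le1$. Implicit constants in this proof are independent of $a$. Let $D$ be the part of $\{x=r_0=0,\ |\kappa|\le a\}$ in a fixed ball containing $\supp\chi_*$ in its interior. Split it into
\[
 D_1=D\cap\{|H_{r_0}\kappa|\le a^{1/5}\},\qquad D_2=D\setminus D_1,
\]
and put $T_1=\epsilon_2a^{2/5}$ and $T_2=\epsilon_2a^{1/2}$, with $\epsilon_2$ small and fixed.

For $i=1,2$ consider the boxes of length $T_i$ with $t_0\in T_i\Z$ and $(y,\eta)(t_0)\in caT_i\Z\times ca\Z$. If $c$ is small, their halves cover the glancing set. Their fixed dilates have bounded overlap. Let $\mathcal F_i$ consist of those which meet $D_i$. At some time in such a box, $|\kappa_\gamma|\lesssim a$ and $T_i^2|\dot\kappa_\gamma|\lesssim\epsilon_2^2a$. Since $T_i^3\le a^{6/5}$, condition~\eqref{eq:flat} holds.

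Order the boxes of $\mathcal F_1\cup\mathcal F_2$ and put
\[
 b_\cB=\chi_*\beta_\cB\prod_{\cB'<\cB}(1-\beta_{\cB'}),\qquad u_\cB=\Op(b_\cB)u.
\]
The cutoff $\chi_*-\sum b_\cB$ satisfies~\eqref{eq:nondegenerate} with $c=c(a)$. It contributes $C(a)h^{-\mu(q)}$.

At a point $(x,z)$ choose $\cB$ with $|u_\cB|$ largest. Only $O(1)$ boxes over that point have their value of $\eta(t)$ within $C_4a$ of that of $\cB$. For the others we use $|u_{\cB'}|\le|u_\cB u_{\cB'}|^{1/2}$. If $C_4$ is large, the values of $\partial_\eta r/\partial_\tau r$ on two such boxes differ by at least $a$ over this point. After a cutoff in $t$, Lemma~\ref{lem:transversal} applies to each of these products. Therefore
\begin{equation}\label{eq:broad}
 \|\Op(\chi_*)u\|_q\le C(a)h^{-\mu(q)}+C\Big(\sum_\cB\|u_\cB\|_q^q\Big)^{1/q}.
\end{equation}

Lemma~\ref{lem:flux}(a) gives $m_\cB\lesssim1$. We claim that
\begin{equation}\label{eq:masses}
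 \sum_\cB m_\cB\lesssim a^{-2/5}.
\end{equation}
For $\mathcal F_1$, and for all the terms containing $Pu$, this follows from bounded overlap. For $\cB\in\mathcal F_2$, the symbol $\widetilde\beta_\cB$ is supported in a bounded part of
\[
 \Omega=\{|\kappa|\le Ca^{1/2},\ |H_{r_0}\kappa|\ge a^{1/5}/2,\ |x|\le a\}.
\]
Let $g$ be smooth, odd and nondecreasing, equal to zero on $[0,1/4]$ and to one on $[1/2,\infty)$. Let $\chi(z,\zeta)\ge0$ be a fixed compactly supported symbol equal to one on this bounded part. Put
\[
 G=\arctan(\kappa/a^{1/2})\,g(H_{r_0}\kappa/a^{1/5})\,\psi(x/ca^{1/5})\,\chi.
\]
For small $c$, the functions $H_r\kappa=H_{r_0}\kappa+O(|x|)$ and $H_{r_0}\kappa$ have the same sign on $\supp G$. Hence
\[
 H_rG\ge c'a^{-3/10}\chi\1_\Omega-Ca^{-1/5},\qquad|\partial_xG|\lesssim a^{-1/5}.
\]
On the other hand,
\[
 \tfrac ih[P,\Op^w(G)]=\Op^w(H_rG)+2\Op^w(\partial_xG)hD_x+O_a(h),
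\]
and the expectation of the left side in $u$ is $O(1)$. The sharp G\aa rding inequality and~\eqref{eq:local} give $\sum_{\mathcal F_2}\|\Op(\widetilde\beta_\cB)u\|^2\lesssim a^{1/10}$. Dividing by $T_2$ proves~\eqref{eq:masses}.

Lemma~\ref{lem:rescale} now gives $\sum\|u_\cB\|_q^q\lesssim a^{q-4-2/5}(\cA(h)h^{-\mu(q)})^q$. Insert this in~\eqref{eq:broad}. Parameters larger than $h_0(a)$ contribute at most $C(a)$ to $\cA$, so
\[
 \cA(h)\le C(a)+Ca^{1-q_0/q}\cA(h).
\]
Since $q>q_0$, a small fixed $a$ allows us to absorb the last term.
\end{proof}

\subsection{Reduction to the model}
Let $u=\Pi_\lambda f$ with $\|f\|=1$. Then $\|(h^2\Delta_g+1)u\|\lesssim h$, and elliptic regularity gives $\|u\|_{H^2_h}\lesssim1$. In the interior we use the quasimode form of Sogge's estimate~\cite{KTZ}. It states that, for a smooth metric and $v$ supported in a fixed compact set,
\begin{equation}\label{eq:interior}
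 \|v\|_q\lesssim h^{-\mu(q)}\big(\|v\|+h^{-1}\|(h^2\Delta_g+1)v\|\big).
\end{equation}

Near the boundary use normal coordinates $(x,z)$, with $x\ge0$ the distance to $\partial M$. Multiply $u$ by a coordinate cutoff which is independent of $x$ near $x=0$. Extend it oddly in the Dirichlet case and evenly in the Neumann case. The extension is bounded in $H^2_h(\R^3)$. First-order terms contribute $O(h)$, so it satisfies $N_1(u)\lesssim1$ for the symbol
\[
 r(x,z,\zeta)=\sum g^{jk}(x,z)\zeta_j\zeta_k-1,
\]
where the coefficients are extended smoothly to $\R^3$. By ellipticity the part of $u$ with $|\zeta|\ge C$ is $O(h)$ in $H^1_h$, and~\eqref{eq:Sobolev} applies to it. For the rest we may change $r$ so that it is constant for large $\zeta$. It remains to prove~\eqref{eq:goal} near each point of a compact set.

Lemma~\ref{lem:bounce} used only the bounds on $R'$ and $[R(x),R_0]$, and the estimate for $P_\pm$. With~\eqref{eq:interior} in place of Lemma~\ref{lem:smooth}, it holds here for $T\asymp\theta\asymp1$ and $\|f\|_X=h^{\mu(q)}\|\Op(\chi)f\|_q$. As in Corollary~\ref{cor:nonglancing}, this treats all nonglancing points.

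At a glancing point choose the coordinates $z$ so that $\partial_\tau r_0>0$. Then $c_2>0$, because $r_0+1$ is a positive definite quadratic form. Apply Lemma~\ref{lem:rescale} with $T=a^2$ and $a$ small and fixed. Condition~\eqref{eq:flat} holds, and Proposition~\ref{prop:model} gives~\eqref{eq:goal} near the point.

This proves~\eqref{eq:main} for $22/5<q<5$. The range $5\le q\le\infty$ is the theorem of Smith and Sogge~\cite{SS}. Interpolating between $L^2$ and an exponent slightly larger than $22/5$ gives~\eqref{eq:main-low}, since $\mu(q_0)=\frac7{22}=\frac76(\frac12-\frac1{q_0})$.\qed

\section{Sharpness}\label{sec:sharp}
We recall two standard families of eigenfunctions on the unit ball of $\R^3$; compare~\cite{Grieser,SS}. Both exist for either boundary condition. Let $\varrho$ be the radial variable.

\begin{example}[Radial modes]
The radial eigenfunctions $\varrho^{-1}\sin(\lambda\varrho)$ have $L^2$ norm $\asymp1$ and size $\asymp\lambda$ on $\varrho\le\lambda^{-1}$. Their $L^q$ norms are $\gtrsim\lambda^{1-3/q}$. So the exponent in~\eqref{eq:main} is sharp.
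\end{example}

\begin{example}[Whispering gallery modes]
Let $u$ be the normalized lowest eigenfunction whose angular part is $(x_1+ix_2)^k/\varrho^k$, and let $\lambda^2$ be its eigenvalue. A trial function supported in $1-\varrho\asymp k^{-2/3}$ gives $\lambda^2\le k^2+Ck^{4/3}$. The angular energy gives $\lambda^2\ge k^2\int\varrho^{-2}|u|^2$. Hence $\lambda\asymp k$ and $\int(1-\varrho)|u|^2\lesssim k^{-2/3}$. The angular factor is concentrated within $Ck^{-1/2}$ of the equator. Half of the mass therefore lies in a set of volume $O(\lambda^{-7/6})$, and H\"older's inequality gives
\[
 \|u\|_q\gtrsim\lambda^{\frac76(\frac12-\frac1q)}.
\]
Thus~\eqref{eq:main-low} is sharp up to $\lambda^\epsilon$, and~\eqref{eq:main} fails for every $q<22/5$.
\end{example}

\end{document}
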